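\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[headings]{fullpage}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newcommand{\ZZ}{\mathbf Z}
\newcommand{\RR}{\mathbf R}
\newcommand{\FF}{\mathbf F}
\newcommand{\DD}{\mathscr D}
\newcommand{\TT}{\mathscr T}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\col}{col}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremintro}{Theorem}
\theoremstyle{definition}
\newtheorem*{defintro}{Definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\title[Rigid diagrams and kissing numbers]{Rigid diagrams of finite sets\\ with an application to kissing numbers of lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

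\begin{document}

\begin{abstract}
We build diagrams of finite sets on which every sparse compatible family of integral measures comes from a global measure. We deduce that in every large dimension $n$, some lattice has at least $\exp(n/(\log n)^{C\log\log n})$ shortest vectors.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

How many spheres can touch a given one in a lattice packing? This is one of the oldest questions in the geometry of numbers. In dimension $n$ the answer is at most exponential in $n$, whereas the best lower bound in the literature is exponential in $\sqrt n$.

In this article we determine the logarithm of the answer up to a factor $(\log n)^{O(\log\log n)}$. Our tool is a local-to-global principle for integral measures with small support.

\subsection*{The classical setting}

\begin{defintro}
The \emph{kissing number} of a lattice in a normed space is the number of its shortest non-zero vectors. We write $\tau_n$ for the largest kissing number of a lattice in the Euclidean space $\RR^n$.
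\end{defintro}

Reduction modulo $2$ shows that $\tau_n\leq 2^{n+1}$. For sixty years the best lower bound was the one of the Barnes--Wall lattices, $\log\tau_n\gg(\log n)^2$, computed by Leech \cite{Leech}. An exponential bound was announced by Vl\u adu\c t \cite{Vladut}, but Bennett, Golovnev and Stephens-Davidowitz \cite{BGS} showed that its proof is invalid. The current record,
\[
\log \tau_n\geq (2-o(1))\sqrt n,
\]
is due to Laarhoven and Kominers \cite{LK}.

\subsection*{Locally dense subspaces and main results}

A norm on $\RR^n$ is \emph{symmetric} if it is invariant under permutations and sign changes of the coordinates. All $\ell^p$-norms are symmetric.

\begin{theoremintro}[Kissing numbers]\label{thm:kissing}
There is a constant $C$ such that, for every large $n$, some lattice of rank $n$ in $\ZZ^n$ has kissing number at least
\[
\exp\left(\frac{n}{(\log n)^{C\log\log n}}\right)
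\]
for every symmetric norm. In particular $\tau_n$ satisfies this lower bound.
\end{theoremintro}

This falls short of an exponential bound: we do not decide whether $\log\tau_n\gg n$. Theorem~\ref{thm:kissing} is deduced from the following statement about real subspaces, in which the constant $2$ is optimal.

\begin{theoremintro}[Local density]\label{thm:density}
There is a constant $C$ such that, for every large $n$, there are an integer $w$ and a set $\mathcal X\subset\{0,1\}^n$ of vectors with exactly $w$ non-zero entries, with the following properties:
\begin{enumerate}
\item $\log|\mathcal X|\geq n/(\log n)^{C\log\log n}$;
\item every non-zero vector in the real span of the differences of elements of $\mathcal X$ has at least $(2-o(1))w$ non-zero entries.
\end{enumerate}
\end{theoremintro}

\subsection*{Relation with earlier works}

\subsubsection*{Kissing numbers of codes and lattices}
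Binary linear codes with exponentially many words of minimum weight were found by Ashikhmin, Barg and Vl\u adu\c t \cite{ABV}. The obstacles to lifting them to lattices are discussed in \cite{BGS}. Independently of \cite{LK}, Bennett, Hhan, Li and Stephens-Davidowitz \cite{BHLS} obtained kissing numbers $\exp((1-o(1))\sqrt n)$ in every $\ell^p$-norm, and exponential ones for $p>2$. They also made explicit the link with the locally dense lattices of complexity theory, of which Theorem~\ref{thm:density} provides an instance. The Euclidean bounds of \cite{LK,BHLS} come from variants of Craig's lattices, for which see also \cite{DNR}.

\subsubsection*{Tables of integers}
Compatible families of integral measures are the super-assignments of Dinur, Kindler, Raz and Safra \cite{DKRS}. The work closest to ours in method is the hardness theorem of Hair and Sahai \cite{HS} for the shortest vector problem. We take from it the use of the expanders of Kalev and Ta-Shma \cite{KT} to prevent cancellations, the counting with multiplicities behind Lemma~\ref{lem:jets}, and the transport of a label along unique matches. Section~\ref{sec:circuits} is a variant of their encoding, which rests on the arithmetisation of Babai, Fortnow and Lund \cite{BFL}.

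Three further ingredients are borrowed from the theory of codes and expanders. The third step of the proof of Proposition~\ref{prop:gluing} follows Viderman's analysis of tensor codes \cite{Viderman}. The recursion of Section~\ref{sec:outer} is modelled on that of Ben-Sasson and Sudan \cite{BS}. Lemma~\ref{lem:power} combines a spectral expander with a small lossless one, in the manner of Capalbo, Reingold, Vadhan and Wigderson \cite{CRVW}.

\subsection*{Main ideas}

Let a finite set $V$ map compatibly to all the sets, or \emph{tables}, of a diagram. An element of $V$ gives a Dirac measure on each table, and hence a vector of zeros and ones satisfying the linear equations of compatibility. Suppose that the diagram is rigid, in the sense that every sparse solution of these equations is a combination of few elements of $V$. If few elements of $V$ stay distinct in most tables, we get a statement like Theorem~\ref{thm:density}. Its dimension is the sum of the sizes of the tables.

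We first construct a rigid diagram in which the number $N$ of tables is not much larger than $\log|V|$. However, each of its tables has more than $N$ elements, so that the dimension is worse than quadratic in $N$. Since an element of $V$ uses only one entry per table, nearly all of this space is wasted.

We therefore merge the tables into a single one, on which elements of $V$ give measures supported on $N$ points. We then replace this table, step by step, with a few smaller ones, preserving rigidity each time. After $O(\log\log N)$ steps we are left with $(\log N)^{O(\log\log N)}$ tables, whose sizes exceed $N$ by a factor of the same shape. Reaching such a small size requires a Fourier-analytic estimate for power sums. A last application of the pigeonhole principle removes the few entries that have become larger than one.

\subsection*{Organisation of the paper}

Section~\ref{sec:diagrams} sets up the language of diagrams and lossless families, and Section~\ref{sec:lossless} provides the two families that we need. The local-to-global principle is proved in Section~\ref{sec:gluing}. It is used in Section~\ref{sec:outer} to construct the rigid diagram, and in Section~\ref{sec:shrinking} to reduce the size of its tables. The two theorems are proved in Section~\ref{sec:application}.

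\subsection*{Notations and conventions}

Our main parameter is a large integer $k$ of the form
\[
k=k_0^{2^t},\qquad 2^t\leq k_0\leq 4^{t+1}.
\]
The ratio of two consecutive such integers is less than $3$. We put $L=\lceil\log_2k\rceil$ and $\varepsilon=1/L$, so that $2^t\leq L$ and $k_0\leq 4L^2$. A quantity is \emph{moderate} if it is at most $L^{O(\log L)}$.

The \emph{capacity} $K$ is an integer with $2\leq K\leq k^3$, chosen in Section~\ref{sec:application}. Implied constants are absolute, and in particular they do not depend on $K$.

By Linnik's theorem there is a prime $p\equiv1\bmod k^2$ with $p\leq k^{O(1)}$. We write $F=\FF_p$ and fix an integer $s=O(L)$ with $2^s\geq pk^3$. A subscript ${<\kappa}$ on a polynomial ring bounds the degree in each variable. Averages over finite sets are uniform.

\section{Diagrams of finite sets}\label{sec:diagrams}

This section defines the linear systems that we work with and the way in which one of them can replace another.

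\subsection{Measures and lossless families}

A \emph{measure} on a finite set $T$ is an element $\mu$ of the free abelian group $\ZZ[T]$. Its \emph{mass} is the sum of its coefficients, and $\|\mu\|$ is the cardinality of its support. A map $\varphi:T\to T'$ induces a pushforward $\varphi_*$, which preserves the mass and does not increase $\|\cdot\|$.

Given $S\subset T$, we say that $x\in S$ is \emph{isolated} by $\varphi$ if no other element of $S$ has the same image. If $x\in\supp\mu$ is isolated, the coefficient of $\varphi(x)$ in $\varphi_*\mu$ is that of $x$ in $\mu$.

\begin{definition}
A finite family of maps $(\varphi_a:T\to T_a)_{a\in D}$ is \emph{lossless} if, for every $S\subset T$ with $|S|\leq K$, the number of elements of $S$ not isolated by $\varphi_a$ is at most $\varepsilon|S|$ on average over $a$.
\end{definition}

If each $T_a$ carries a lossless family indexed by the same set $D'$, the composite maps form a family indexed by $D\times D'$. Iterating, we obtain \emph{composites of $j$ lossless families}.

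\begin{lemma}\label{lem:basic}
Let $(\varphi_a)$ be a composite of $j$ lossless families on $T$, with $j\varepsilon<1$.
\begin{enumerate}
\item If $|S|\leq K$, at most $j\varepsilon|S|$ elements of $S$ are not isolated, on average.
\item Two distinct elements of $T$ have the same image for at most a proportion $j\varepsilon$ of the indices.
\item If $\|\mu\|\leq K$, the average of $\|\varphi_{a*}\mu\|$ is at least $(1-j\varepsilon)\|\mu\|$.
\item If $\|\mu\|+\|\mu'\|\leq K$ and $\varphi_{a*}\mu=\varphi_{a*}\mu'$ for all $a$, then $\mu=\mu'$.
\end{enumerate}
\end{lemma}

\begin{proof}
The elements that cease to be isolated at the $i$-th stage have distinct images after $i-1$ stages. These images are not isolated, in the image of $S$, by the $i$-th map. So there are at most $\varepsilon|S|$ of them on average, which gives (1). The other points follow by taking for $S$ a pair, $\supp\mu$ or $\supp(\mu-\mu')$.
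\end{proof}

\subsection{Solutions and refinements}

\begin{definition}
A \emph{diagram} consists of finitely many finite sets, its \emph{tables}, and finitely many maps between them, its \emph{arrows}. Loops and parallel arrows are allowed. Elements of tables are called \emph{labels}.

A \emph{solution} is a family $\lambda=(\lambda_T)$ of measures on the tables such that $\alpha_*\lambda_T=\lambda_{T'}$ for every arrow $\alpha:T\to T'$. We put $|\lambda|=\max_T\|\lambda_T\|$.
\end{definition}

\begin{definition}
A \emph{refinement of cost $C$} of a diagram $\DD$ is a diagram $\DD'$ in which each table $T'$ comes with a map $T\to T'$ from a table of $\DD$. We call $T'$ a \emph{child} of $T$. Writing $\pi$ for the pushforward along these maps, we require the following.
\begin{itemize}
\item[(R1)] If $\lambda$ is a solution of $\DD$, then $\pi(\lambda)$ is a solution of $\DD'$.
\item[(R2)] Every solution $\lambda'$ of $\DD'$ with $|\lambda'|\leq K/C$ equals $\pi(\lambda)$ for a solution $\lambda$ of $\DD$ with $|\lambda|\leq C|\lambda'|$.
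\item[(R3)] Each table $T$ has some \emph{principal} children, whose number does not depend on $T$, and the maps to them form a lossless family.
\end{itemize}
A refinement depending on a random choice is \emph{separating} if two given distinct labels of a table have the same image in a given child with probability at most $1/K$.
\end{definition}

\begin{notation}
For a measure $\mu$ with non-negative coefficients, the number of \emph{collisions} is $\col(\mu)=\sum_x\binom{\mu(x)}2$. If $\mu$ has mass $N$ and $\varphi$ is the map to a child in a separating refinement, then
\begin{equation}\label{eq:collisions}
\mathbf E\,\col(\varphi_*\mu)\leq\col(\mu)+N^2/K.
\end{equation}
\end{notation}

\section{Two lossless families}\label{sec:lossless}

Both of our families rely on the following theorem, which we state in terms of the number of distinct jets.

\begin{theorem}[Kalev--Ta-Shma \cite{KT}]\label{thm:KT}
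Let $q$ be a prime and let $15\leq e\leq\kappa\leq q$ be integers. For $a\in\FF_q$, let $J_a$ be the reduction modulo $(Y-a)^e$. Then every $S\subset\FF_q[Y]_{<\kappa}$ satisfies
\[
\sum_{a\in\FF_q}\bigl(|S|-|J_a(S)|\bigr)\leq\frac{\kappa(e+1)}2\,(q|S|)^{1/(e+1)}\,|S|.
\]
\end{theorem}

We will use it together with the remark that at most $2(|S|-|\varphi(S)|)$ elements of $S$ are not isolated by a map $\varphi$.

\subsection{Jets of tuples of polynomials}

\begin{lemma}\label{lem:jets}
Let $\Sigma\subset F$ with $|\Sigma|\geq\kappa L^4$, and let $\nu\geq1$ be arbitrary. The componentwise reductions $J_a$ modulo $(Y-a)^s$, for $a\in\Sigma$, form a lossless family on $(F[Y]_{<\kappa})^\nu$.
\end{lemma}

\begin{proof}
If $\kappa\leq s$ the maps are injective. Otherwise put $\Lambda=\kappa(s+1)$. By Theorem~\ref{thm:KT} and the choice of $s$, a set $S'$ of $i\leq K$ polynomials satisfies
\begin{equation}\label{eq:KT}
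\sum_a\bigl(|S'|-|J_a(S')|\bigr)\leq2\Lambda(i-1),
\end{equation}
the case $i=1$ being trivial.

Let $S$ be a set of at most $K$ tuples. Fix the first $j-1$ components, and split the tuples of $S$ that have these components into classes according to the $j$-th one. Order the classes so that their sizes satisfy $m_1\geq m_2\geq\cdots$. A class is \emph{lost at $a$} if its $j$-th component has the same jet at $a$ as that of an earlier class. By \eqref{eq:KT} and summation by parts, the total size of the lost classes, summed over $a$, is at most $2\Lambda\sum_{i\geq2}m_i$.

We now sum over $j$ and over the first $j-1$ components. A class other than the first contains at most half of the tuples being split, so each tuple lies in at most $\log_2K$ such classes. The tuples lying in no class lost at $a$ have distinct images, as one sees on the first component where two of them differ. Hence
\[
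\sum_a\bigl(|S|-|J_a(S)|\bigr)\leq2\Lambda|S|\log_2K=O(\kappa L^2|S|).
\]
Dividing by $|\Sigma|$ gives the lemma.
\end{proof}

\subsection{Power sums}\label{sec:power}

The next family remains lossless on sets that are not much smaller than its target. Let $q$ be a prime, let $r\geq1$ satisfy $r^4\leq q$, and put $Z=\FF_q^r$. Let $u\geq112$ be a multiple of $8$. Assume that
\begin{equation}\label{eq:q}
K\leq|Z|,\qquad u^2q^{-1/10}+2/q\leq\varepsilon.
\end{equation}
For $x\in\FF_q^u$ put
\[
G(x)=\sum_{i=1}^u(x_i,x_i^2,\dots,x_i^r)\in Z,
\]
and let $J_a(x)\in\FF_q^{7u/8}$ be the reduction of $\sum_i x_iY^{i-1}$ modulo $(Y-a)^{7u/8}$.

\begin{lemma}\label{lem:power}
For any linear map $O:\FF_q^u\to Z$, the maps
\[
(z,x)\longmapsto\bigl(z+Ox+jG(x),\,J_a(x)\bigr),\qquad(j,a)\in\FF_q^2,
\]
form a lossless family on $Z\times\FF_q^u$.
\end{lemma}

\begin{proof}
Let $\psi_j(z,x)$ be the first component. If $\chi$ is a non-trivial character of $Z$, Weil's bound for exponential sums of degree at most $r<q$ gives
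\[
\Bigl|\sum_{x}\chi(G(x))\Bigr|\leq(r\sqrt q)^u\leq q^{3u/4}.
\]
Let $j\neq j'$ and $A,A'\subset Z$. The pairs $(z,x)$ with $\psi_j\in A$ and $\psi_{j'}\in A'$ correspond to the pairs $(z',x)$ with $z'\in A$ and $z'+(j'-j)G(x)\in A'$. By orthogonality of characters, the Cauchy--Schwarz inequality and Parseval's formula, their number is at most
\begin{equation}\label{eq:mixing}
q^u\frac{|A||A'|}{|Z|}+q^{3u/4}\sqrt{|A||A'|}.
\end{equation}

Let $|S|\leq K$ and $\theta=q^{3u/4+3}$. An element of $S$ is \emph{heavy for $j$} if its fibre under $\psi_j$ contains more than $\theta$ elements of $S$. There are at most $|S|/\theta$ such fibres. By \eqref{eq:mixing}, at most $2|S|/q^3$ elements are heavy for two given values of $j$, so at most $|S|/q$ are heavy for more than one value. On average over $j$, there are therefore at most $2|S|/q$ heavy elements.

Now let $S'$ be the intersection of $S$ with a fibre of $\psi_j$, with $|S'|\leq\theta$. Its elements are determined by $x$. Since $(3u/4+4)/(7u/8)\leq9/10$, Theorem~\ref{thm:KT} shows that on average over $a$, at most $u^2q^{-1/10}|S'|$ of them are not isolated by $J_a$. We conclude by \eqref{eq:q}.
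\end{proof}

\section{Gluing measures}\label{sec:gluing}

We now prove the local-to-global principle, first in an abstract form and then for polynomials.

\subsection{Grids}

A \emph{face} of $D^d$ is a subset obtained by fixing some of the coordinates. Planes, lines and points are the faces with two, one and zero free coordinates.

\begin{definition}
A \emph{grid} is a family of finite sets $V_\Phi$, indexed by the faces $\Phi$ of $D^3$, with restriction maps $V_\Phi\to V_{\Phi'}$ for $\Phi'\subset\Phi$ that are compatible with composition. We write $V=V_{D^3}$ and require the following.
\begin{itemize}
\item[(G1)] For every plane or line $\Phi$, the restrictions obtained by fixing a given free coordinate of $\Phi$ form a lossless family.
\item[(G2)] Suppose that labels are given on at least half of the planes of the first direction and on at least half of those of the second, and that any two of different directions agree on their common line. Then they are the restrictions of one element of $V$.
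\end{itemize}
\end{definition}

\begin{proposition}[Gluing]\label{prop:gluing}
Suppose that measures $\lambda_\Phi$ are given on the planes of a grid, with $\|\lambda_\Phi\|\leq M\leq K/3$, and that the two planes through any line induce the same measure on it. Then they are the pushforwards of a measure $\mu$ on $V$ with $\|\mu\|\leq2M$.
\end{proposition}

\begin{proof}
It suffices to prove the following claim: \emph{if the largest support of such a family has size $m$ with $0<m\leq K$, one can subtract from the family a multiple of the pushforward of an element of $V$ so that the average size of the supports drops by at least $1/2$.} Indeed, repeating this operation leads to zero in at most $2M$ steps, during which no support exceeds $3M$.

We write $a,b,c$ for the three coordinates, and $\lambda_{1,a}$, $\lambda_{2,b}$, $\lambda_{3,c}$ for the measures.

\emph{Step 1: triangles.} Apply Lemma~\ref{lem:basic}(3) to a plane with the largest support. In both other directions, the average size of the supports is then at least $(1-\varepsilon)m$. Applying it again to a plane of another direction, we see that this average is at least $(1-2\varepsilon)m$ in every direction.

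A \emph{triangle} at the point $(a,b,c)$ is a triple $(x,y,z)$ of labels, one in the support of each plane through the point, which have the same image at the point and are isolated by the restriction to it. They have the same coefficient. Moreover, $y$ is the unique label of $\supp\lambda_{2,b}$ that agrees with $x$ on the common line. Indeed, the restriction of $x$ is in the support of the measure on the line, so some label agrees with $x$ there; this label has the same image at the point as $y$, and so it equals $y$. The same holds for the other pairs.

On average over the point, each of the three supports has at most $2\varepsilon m$ labels that are not isolated. An isolated label belongs to a triangle unless it has the same image as a non-isolated label of another plane. So on average, at most $6\varepsilon m$ labels of each support belong to no triangle.

\emph{Step 2: one label for most planes.} Let $x\in\supp\lambda_{1,a_0}$. Call $(a,b,c)$ \emph{good} for $(a_0,x)$ if $x$ belongs to a triangle $(x,y,z)$ at $(a_0,b,c)$, and $y$ belongs to a triangle at $(a,b,c)$. On average over $(a_0,a,b,c)$, this fails for at most $12\varepsilon m$ labels $x$. By Step~1 we can fix $(a_0,x)$ for which the good points have density at least $1-13\varepsilon$.

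We apply the uniqueness observed in Step~1 at a good point. The label $y=y_b$ depends only on $b$, and $z=z_c$ depends only on $c$. The second triangle has the form $(x_{abc},y_b,z_c)$, where $x_{abc}$ is determined by $(a,b)$ and also by $(a,c)$.

For each $a$ that occurs in a good point, choose $b(a)$ maximising the number of good points $(a,b(a),c)$. Let $x_a$ be the common value of $x_{a,b(a),c}$ at these points. Then $x_{abc}=x_a$ whenever both $(a,b,c)$ and $(a,b(a),c)$ are good. Hence $(x_a,y_b,z_c)$ is a triangle on a set $\Omega\subset D^3$ of density at least $1-26\varepsilon$. All these labels have the same coefficient $\gamma$ as $x$.

\emph{Step 3: a global element.} Call a plane \emph{typical} if $\Omega$ has density at least $3/4$ in it. In each direction, the proportion of typical planes is at least $1-104\varepsilon$. If the planes $a$ and $b$ are typical, then for at least half of the values of $c$, the label $z_c$ agrees with both $x_a$ and $y_b$ on the respective lines. So $x_a$ and $y_b$ agree at half of the points of their common line. By Lemma~\ref{lem:basic}(2), they agree on the line. The same argument applies to any two typical planes of different directions.

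By (G2), some $v\in V$ restricts to all typical $x_a$ and $y_b$. If $c$ is typical, $z_c$ agrees with $v$ on the line $(a,c)$ for all typical $a$. Hence $z_c$ is the restriction of $v$, by Lemma~\ref{lem:basic}(2) again. Subtracting the pushforward of $\gamma v$ removes one label from the support of each typical plane and adds at most one to the others. The average drops by at least $1-208\varepsilon\geq1/2$.
\end{proof}

\subsection{Polynomial grids}\label{sec:polygrids}

Let $d\geq2$ be a constant. Let $V$ be a finite direct sum of spaces
\[
F[Y_1]_{<\kappa_1}\otimes\cdots\otimes F[Y_d]_{<\kappa_d},
\]
where the bounds $\kappa_i\leq\kappa$ may depend on the summand. Let $\Sigma\subset F$ with $|\Sigma|\geq\kappa L^4$. For a face $\Phi$ of $\Sigma^d$, we define $V_\Phi$ by replacing the $i$-th factor with $F[Y_i]/(Y_i-a)^s$ whenever the $i$-th coordinate is fixed to $a$ on $\Phi$. The restriction maps are the reductions.

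\begin{proposition}\label{prop:polygrid}
Suppose that measures $\lambda_\Phi$ are given on the planes of $\Sigma^d$, with $\|\lambda_\Phi\|\leq M\leq K/2^{d+2}$, and that all planes through any point induce the same measure on it. Then they are the pushforwards of a measure $\mu$ on $V$ with $\|\mu\|\leq2^dM$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:jets}, fixing a free coordinate of any face gives a lossless family. So by Lemma~\ref{lem:basic}(4), a measure on a face with at most $K/2$ labels in its support is determined, among such measures, by what it induces on the points.

We show by induction on $e\geq2$ that each face of dimension $e$ carries a measure, with support of size at most $2^{e-2}M$, which induces the given measures on its points. For $e\geq3$, choose three free coordinates of the face. The subfaces obtained by fixing some of them satisfy (G1).

To check (G2), we work in one summand, which we write $C_1\otimes C_2\otimes W$, where $C_1$ and $C_2$ correspond to the first two chosen coordinates. Let $E_i$ be the direct sum of the jet spaces at the points of a subset of $\Sigma$ of density at least $1/2$. Then $C_i$ injects into $E_i$, and compatible labels form an element of
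\[
(E_1\otimes C_2\otimes W)\cap(C_1\otimes E_2\otimes W)=C_1\otimes C_2\otimes W.
\]
So we have a grid. The measures provided by induction on its planes agree on its lines, since they induce the same measures on the points of $\Sigma^d$. Proposition~\ref{prop:gluing} completes the induction.

Finally, the measure obtained for $e=d$ induces each $\lambda_\Phi$, since it induces the same measures on points.
\end{proof}

\section{A rigid diagram for polynomials in two variables}\label{sec:outer}

In this section we attach to $F[x,y]_{<k}$ a rigid diagram with about $k^2$ tables, and then we merge its tables.

\subsection{The recursion}

For $0\leq j\leq t$ put $k_j=k_0^{2^j}$. Let $A$ be a finite-dimensional $F$-vector space, and let $B$ be a set of at least $L^4$ elements of $F^\times$ that are $k_j$-th powers. We put
\[
V_j(A)=A\otimes F[x,y]_{<k_j},\qquad\Sigma_j(B)=\{a\in F^\times: a^{k_j}\in B\},
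\]
so that $|\Sigma_j(B)|=k_j|B|$.

We define a diagram $\TT_j(A,B)$, together with maps from $V_j(A)$ to its tables that commute with the arrows. Among its tables are the \emph{ports}
\[
A\otimes F[x,y]/\bigl((x-a)^s,(y-b)^s\bigr),\qquad(a,b)\in\Sigma_j(B)^2,
\]
to which $V_j(A)$ maps by reduction. The diagram $\TT_0(A,B)$ consists of the table $V_0(A)$, the ports, and these reductions.

Let $j\geq1$ and $\kappa=k_{j-1}$. The substitution $(Y_1,Y_2,Y_3,Y_4)=(x,x^\kappa,y,y^\kappa)$ identifies $V_j(A)$ with $A\otimes F[Y_1,\dots,Y_4]_{<\kappa}$. We are in the setting of Section~\ref{sec:polygrids}, with
\[
\Sigma=\Sigma_{j-1}(B)=\{a^\kappa: a\in\Sigma_j(B)\}.
\]
Let $\Phi$ be a plane of $\Sigma^4$ whose fixed coordinates have the values $a'$ and $b'$. Then $V_\Phi=V_{j-1}(A_\Phi)$, where $A_\Phi$ is the tensor product of $A$ with two jet spaces. The set $B_\Phi=B\cup\{a',b'\}$ consists of $\kappa$-th powers.

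\begin{definition}
The diagram $\TT_j(A,B)$ is the disjoint union of the $\TT_{j-1}(A_\Phi,B_\Phi)$ over all planes $\Phi$ of $\Sigma^4$, with the following additions.
\begin{enumerate}
\item For each point of $\Sigma^4$, we add its jet space. It receives an arrow, the natural isomorphism, from the corresponding port of each of the six planes through the point.
\item For $(a,b)\in\Sigma_j(B)^2$, we add the port $(a,b)$. It receives an arrow from the port $(a,b)$ of the plane $Y_2=a^\kappa$, $Y_4=b^\kappa$, induced by the substitution.
\end{enumerate}
\end{definition}

The source of the arrow in (2) exists by the choice of $B_\Phi$. The arrow is well defined because $x-a$ divides $x^\kappa-a^\kappa$.

\begin{lemma}\label{lem:rigid}
Every solution $\lambda$ of $\TT_j(A,B)$ with $|\lambda|\leq K/64^j$ is the pushforward of a measure $\mu$ on $V_j(A)$ with $\|\mu\|\leq64^j|\lambda|$.
\end{lemma}

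\begin{proof}
This is clear for $j=0$. For $j\geq1$, induction gives a measure on each $V_\Phi$, with support of size at most $64^{j-1}|\lambda|\leq K/64$. The arrows of type (1) show that these measures agree on points. Proposition~\ref{prop:polygrid} then gives $\mu$. It induces $\lambda$ on the added tables too, since each of them is the target of an arrow from one of the $\TT_{j-1}(A_\Phi,B_\Phi)$.
\end{proof}

\subsection{Size of the diagram}

From now on $V=V_t(F)$, so that $|V|=p^{k^2}$. We choose a set $B$ of exactly $L^4$ non-zero $k$-th powers, which is possible as $p>k^2$.

The sets $B_\Phi$ met in the construction of $\TT_t(F,B)$ have at most $L^4+2t\leq2L^4$ elements. So the largest number $N_j$ of tables in one of the diagrams $\TT_j$ that occur satisfies $N_0\leq L^{O(1)}$ and
\[
N_j/k_j^2\leq24L^8\,N_{j-1}/k_{j-1}^2+L^{O(1)}.
\]
Hence $N_t/k^2$ is moderate. The dimension of $A$ is multiplied by $s^2$ at each step, so labels can be written with a moderate number of bits.

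We attach to each port of $\TT_t(F,B)$ a chain of $L\lceil N_t/k^2\rceil$ copies of it, joined by identity arrows. Let $\DD_0$ be the resulting diagram and $N$ its number of tables. Then $N/k^2$ is moderate, and Lemma~\ref{lem:rigid} still holds for $\DD_0$.

The copies account for a proportion at least $1-\varepsilon$ of the tables. The maps from $V$ to the ports form a composite of two lossless families, by Lemma~\ref{lem:jets}. So if $\lambda$ is the pushforward to $\DD_0$ of a measure $\mu$ on $V$ with $\|\mu\|\leq K$, then
\begin{equation}\label{eq:outer}
\sum_T\|\lambda_T\|\geq(1-3\varepsilon)N\|\mu\|.
\end{equation}

\subsection{Merging the tables}

\begin{definition}
A diagram has \emph{complexity at most $h$} if each table $T$ satisfies the following conditions. It is a set of bit strings of one length, and it is the source of at most $h$ arrows. Moreover, a circuit of NAND gates with at most $h$ wires, inputs included, decides membership in $T$ and computes these arrows.
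\end{definition}

\begin{proposition}\label{prop:merge}
Let $X$ be the disjoint union of the tables of $\DD_0$. There is a diagram $\DD_1$, of moderate complexity and with moderately many tables, such that:
\begin{enumerate}
\item $X$ is a table of $\DD_1$, and every other table receives an arrow from $X$;
\item a measure on $X$ extends to a solution of $\DD_1$ if and only if it is a solution of $\DD_0$;
\item the solution given by an element of $V$ has mass $N$ and no collision in every table.
\end{enumerate}
\end{proposition}

\begin{proof}
Give level $-1$ to the tables $V_0(A)$, level $j$ to the other tables introduced in the definition of a $\TT_j$, and levels $t+1,t+2,\dots$ to the successive copies. Every arrow raises the level by one. Each table meets at most $L^{O(1)}$ arrows, which we number.

The \emph{colour} of an arrow consists of the level of its source and its numbers at both ends. There are moderately many colours, and two arrows of the same colour have no common end. So a colour $c$ defines an involution $\iota_c$ of the set of tables, which exchanges the ends of the arrows of that colour and fixes the other tables.

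For $x\in T$, put $v_c(x)=\alpha(x)$ if $T$ is the source of an arrow $\alpha$ of colour $c$, and $v_c(x)=x$ otherwise. For each colour we create a table $X_c$, consisting of all bit strings of a suitable length, and two arrows $X\to X_c$ given by
\[
x\mapsto(T,v_c(x))\quad\text{and}\quad x\mapsto(\iota_cT,v_c(x)).
\]
The two pushforwards of a measure on $X$ are equal exactly when it satisfies the equations of colour $c$. This gives (1) and (2). Point (3) holds because an element of $V$ gives one label in each $T$, and the first arrow remembers $T$.

It remains to bound the complexity. A table of $\DD_0$ is named by a sequence of at most $t$ planes, possibly followed by a point or port and by a position in a chain. In names, we write elements of $F^\times$ as powers of a fixed primitive root. Then powers and roots are computed by arithmetic modulo $p-1$. From a name one can thus recover the sets $B_\Phi$, check that the name is valid, list the arrows at the table with their other ends, and apply these arrows. All this takes time polynomial in $L$ and in the length of the labels, and so it is done by circuits of moderate size.
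\end{proof}

\section{Reducing the size of the tables}\label{sec:shrinking}

The diagram $\DD_1$ has few tables, but they are very large. We first bring the length of the labels down to $L^{O(1)}$ bits, and then to $\log_2K+O(\log L)$ bits.

\subsection{Reducing the complexity}\label{sec:circuits}

\begin{proposition}\label{prop:circuits}
A diagram of complexity at most $h\leq\sqrt k$ has a separating refinement of cost $2^{50}$ and complexity at most $h^{1/2}L^{O(1)}$, in which each table has at most $(hL)^{O(1)}$ children.
\end{proposition}

\begin{proof}
\emph{Fingerprints.} Let $O:\FF_2^h\to\FF_2^{3L}$ be a uniformly random linear map. We pad labels with zeros to length $h$, and we also view them as elements of $F[Y]_{<h}$. The \emph{fingerprints} of a label $x$ are
\[
\varphi_a(x)=\bigl(Ox,\ x\bmod(Y-a)^s\bigr),
\]
where $a$ runs over a fixed set of $hL^4$ elements of $F$. They have $O(L^2)$ bits and form a lossless family, by Lemma~\ref{lem:jets}. The principal children of a table $T$ are the sets $T_a$ of all bit strings of this length, with the maps $\varphi_a$.

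Fix $T$. We extend its circuit so that it also computes the \emph{outputs} $\varphi_a(x)$ and $\varphi_a(\alpha(x))$, for all $a$ and all arrows $\alpha$ with source $T$. This takes at most $h^3L^{O(1)}$ wires. After adding dummy gates, we index the wires by $H^{24}$, where $H\subset F$ has $\eta\leq h^{1/8}L^{O(1)}$ elements. We also give the outputs distinct indices in $H^{24}$.

\emph{Arithmetisation.} Consider the following list of $O(L^2)$ maps $\sigma:H^{24}\to H^{24}$, extended arbitrarily where they are not specified:
\begin{itemize}
\item the identity;
\item two maps $\sigma'$ and $\sigma''$ sending each gate to its two arguments;
\item for each $i$, a map sending the index of each output to the wire of its $i$-th bit;
\item for each bit of $Ox$, the constant map to its wire.
\end{itemize}
Let $Y$ and $Y'$ be two blocks of $24$ variables, which together we call $Y_1,\dots,Y_{48}$. Let $\Gamma_\sigma(Y,Y')$, $\Psi(Y)$ and $\Psi_0(Y)$ be the polynomials of degree less than $\eta$ in each variable that interpolate the indicator functions of the graph of $\sigma$, of the set of gates, and of the accepting wire.

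For unknown polynomials $A(Y')$ and $B_\sigma(Y)$ with the same degree bound, consider
\[
\Gamma_\sigma\cdot(B_\sigma-A),\qquad B_{\rm id}^2-B_{\rm id},\qquad\Psi\cdot(B_{\rm id}-1+B_{\sigma'}B_{\sigma''}),\qquad\Psi_0\cdot(B_{\rm id}-1).
\]
They all vanish on $H^{48}$ if and only if $A$ interpolates the values of the wires for some $x\in T$, and each $B_\sigma$ interpolates $A\circ\sigma$.

Let $P$ be the monic polynomial with simple roots at the points of $H$. By successive Euclidean divisions, a polynomial $R$ of the above list vanishes on $H^{48}$ if and only if
\begin{equation}\label{eq:identity}
R=\sum_{i=1}^{48}P(Y_i)\,U_{R,i},
\end{equation}
where $U_{R,i}$ has degree less than $\eta$, $2\eta$ or $3\eta$ in $Y_j$ according as $j<i$, $j=i$ or $j>i$. With these bounds the $U_{R,i}$ are unique.

The tuples $(A,(B_\sigma),(U_{R,i}))$ form a space $W$ as in Section~\ref{sec:polygrids}, with $d=48$ and $\kappa=3\eta$. We have identified $T$ with the subset of $W$ where all the identities \eqref{eq:identity} hold.

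\emph{The other children.} Choose $\Sigma\supset H$ with $|\Sigma|=3\eta L^4$. For each point $y\in\Sigma^{48}$, we take as a child the set of jets in $W_y$ whose values satisfy the identities at $y$. For each plane $\Phi$, we take the set of labels in $W_\Phi$ that do so at all points of $\Phi$.

The arrows are the restrictions from planes to points, and one more arrow for each output. If the output has index $u$, this arrow starts at the point $(u,u)$ and reads the bits of the output from the values $B_\sigma(u)$, any non-zero value being read as $1$. It ends at $T_a$ for the output $\varphi_a(x)$, and at $T'_a$ for the output $\varphi_a(\alpha(x))$ with $\alpha:T\to T'$.

Conditions (R1) and (R3) are clear. The polynomials $B_\sigma$ attached to constant maps are constant, so the image of $x$ in any child determines $Ox$. As $2^{3L}\geq K$, the separation property follows.

There are $(hL)^{O(1)}$ children. A label of a plane has $\eta^2L^{O(1)}$ bits, and a plane has $\eta^2L^{O(1)}$ points, whose labels have $L^{O(1)}$ bits. Since the restrictions are linear, the complexity is at most $\eta^4L^{O(1)}\leq h^{1/2}L^{O(1)}$.

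\emph{Proof of \textup{(R2)}.} Let $\lambda'$ be a solution with $|\lambda'|\leq K/2^{50}$. For each $T$, Proposition~\ref{prop:polygrid} gives a measure $\mu_T$ on $W$ inducing $\lambda'$ on planes and points, with $\|\mu_T\|\leq2^{48}|\lambda'|$.

Suppose that $S=\supp\mu_T\setminus T$ is not empty. An element of $S$ violates a polynomial identity of degree less than $3\eta$ in each variable. So it satisfies all identities on at most a proportion $48/L^4$ of the points. By Lemma~\ref{lem:basic}(1), some $v\in S$ violates an identity at a point $y$ where it is also isolated in $S$. Its jet at $y$ is not the jet of an element of $T$ either. This jet therefore has a non-zero coefficient in $\lambda'$, although it is not a label of the table at $y$. This is absurd, so $\mu_T$ is a measure on $T$.

Finally, for an arrow $\alpha:T\to T'$, the measures $\alpha_*\mu_T$ and $\mu_{T'}$ have the same pushforward to every $T'_a$. They are equal by Lemma~\ref{lem:basic}(4).
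\end{proof}

\subsection{Elementary diagrams}

Let $q$ be a prime and $Z=\FF_q^r$.

\begin{definition}
A map from $Z\times\FF_q^m$ to itself is \emph{local} if, for some set $I$ of at most three indices, it has the form $(z,x)\mapsto(z+g(x_I),x')$, where $x'_I$ is a function of $x_I$ and $x'$ agrees with $x$ outside $I$. A diagram is \emph{elementary of width $m$} if all its tables are copies of $Z\times\FF_q^m$ and all its arrows are local.
\end{definition}

\begin{lemma}\label{lem:elementary}
Let $\DD$ have complexity at most $h$. There is an elementary diagram $\DD'$ of width $2h$, with $O(h^2)$ times as many tables, whose solutions correspond bijectively to the families $(\lambda^z)_{z\in Z}$ of solutions of $\DD$. Moreover:
\begin{enumerate}
\item for each table $T$ of $\DD$, one table of $\DD'$ carries the measure $(\lambda^z_T)_z$, through an embedding of $Z\times T$;
\item every other table carries a pushforward of one of these measures, and can itself be pushed forward to one of them.
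\end{enumerate}
\end{lemma}

\begin{proof}
None of the arrows will change $z$. We embed $T$ in $\FF_q^{2h}$ by listing the values of the wires of its circuit, followed by zeros. The image is defined by conditions on at most three coordinates each. For each condition we add a loop, given by a local retraction onto the subset where it holds. A measure is fixed by a retraction exactly when it is supported on its image.

For each arrow $\alpha:T\to T'$ we add two chains of $O(h)$ local maps, with new intermediate tables and a common last table. The first chain starts from the table of $T$, copies the bits of $\alpha(x)$ to the second half of the coordinates, and then sets the first half to zero. The second chain does the same with the input bits of $T'$. The two chains give the same measure exactly when $\alpha_*\lambda^z_T=\lambda^z_{T'}$ for all $z$.
\end{proof}

\subsection{Reducing the width}

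\begin{proposition}\label{prop:width}
Assume that $m\geq448$, that $r^4\leq q$, that $K\leq|Z|$ and that $m^2q^{-1/10}+2/q\leq\varepsilon$. Then an elementary diagram of width $m$ has a separating refinement of cost $4$ which is elementary of width $m'=m-\lfloor m/32\rfloor$. Each table has $O(q^4m^2)$ children.
\end{proposition}

\begin{proof}
\emph{A grid.} Put $u=8\lfloor m/32\rfloor$. Choose four disjoint blocks $x^1,\dots,x^4$ of $u$ coordinates, and four independent uniformly random linear maps $O_i:\FF_q^u\to Z$. For $\sigma=(j,a)$ in $D=\FF_q^2$, the \emph{compression} $\varphi_{i,\sigma}$ adds
\[
g_{i,\sigma}(x^i)=O_ix^i+jG(x^i)
\]
to $z$ and replaces $x^i$ by $J_a(x^i)$, with the notation of Section~\ref{sec:power}. Compressions of different blocks commute. Those of one block form a lossless family, whether or not other blocks have been compressed: apply Lemma~\ref{lem:power} separately for each value of the coordinates that they do not touch.

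Compressing the first three blocks therefore gives a family of sets that satisfies (G1). To check (G2), write the labels given in the first two directions as
\[
(z_\sigma,c_\sigma,x^2_\sigma,y_\sigma)\quad\text{and}\quad(z'_\tau,x^1_\tau,c'_\tau,y'_\tau),
\]
where the last entry gathers the remaining coordinates. Agreement on lines shows that all $y_\sigma$ and $y'_\tau$ are equal. It also shows that $c_\sigma=J_a(x^1_\tau)$ for all given $\sigma=(j,a)$ and $\tau$. At least two values of $a$ occur, and two jets determine $x^1_\tau$. So $x^1_\tau=x^1$ does not depend on $\tau$, and likewise $x^2_\sigma=x^2$. The last condition of agreement reads
\[
z_\sigma-g_{1,\sigma}(x^1)=z'_\tau-g_{2,\tau}(x^2).
\]
Both sides are thus equal to one element $z$, and (G2) follows.

\emph{The diagram.} The children of a table $T$ include the targets $T_{i,\sigma}=Z\times\FF_q^{m'}$ of the compressions, for $1\leq i\leq4$ and $\sigma\in D$. Those with $i=1$ are principal.

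For $i<i'$ and $\sigma,\sigma'\in D$, we add a child for the result of both compressions, padded with zeros to width $m'$. The maps to it from $T_{i,\sigma}$ and $T_{i',\sigma'}$ each consist of a translation of $z$ by a sum of functions of single coordinates, followed by a linear endomorphism of $\FF_q^{m'}$. By Gaussian elimination they are composites of $O(m^2)$ local maps. We take these as arrows, and the intermediate tables as further children.

An arrow $\alpha:T\to T'$ involves at most three coordinates, so it misses some block $i$. For each $\sigma$ there is then a local map $\alpha_\sigma:T_{i,\sigma}\to T'_{i,\sigma}$ with $\alpha_\sigma\varphi_{i,\sigma}=\varphi_{i,\sigma}\alpha$. We add these maps as arrows.

Conditions (R1) and (R3) are clear. If two distinct labels have the same image in a child, they have the same image after a certain pair of compressions. This is impossible if they agree on the two blocks concerned. Otherwise the difference of the resulting $Z$-components is uniformly distributed, and it vanishes with probability $1/|Z|\leq1/K$. So the separation property holds.

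\emph{Proof of \textup{(R2)}.} Let $\lambda'$ be a solution with $|\lambda'|\leq K/4$. Proposition~\ref{prop:gluing} gives measures $\mu_T$ with $\|\mu_T\|\leq2|\lambda'|$ that induce $\lambda'$ on $T_{i,\sigma}$ for $i\leq3$. On $T_{4,\sigma}$, the pushforward of $\mu_T$ and the measure given by $\lambda'$ become equal after every compression of the first block. So they are equal, by Lemma~\ref{lem:basic}(4). It follows that $\mu_T$ induces $\lambda'$ on all the children of $T$. The same lemma and the arrows $\alpha_\sigma$ give $\alpha_*\mu_T=\mu_{T'}$.
\end{proof}

\section{Application to kissing numbers}\label{sec:application}

We now put the previous constructions together and prove the results of the introduction.

\subsection{The final diagram}

Starting from $\DD_1$, we apply Proposition~\ref{prop:circuits} as long as the bound $h$ on the complexity exceeds a suitable fixed power of $L$. Each step replaces $h$ by at most $h^{3/4}$ and multiplies the number of tables by $h^{O(1)}$. After $O(\log\log L)$ steps we reach a diagram $\DD_2$ with moderately many tables and complexity at most $h_2=L^{O(1)}$.

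We choose a prime $q=L^{O(1)}$ such that $q\geq(3L)^4$ and $(2h_2)^2q^{-1/10}+2/q\leq\varepsilon$. The capacity will be a power $K=q^r\leq k^3$, so that $r\leq3L$, and we take $Z=\FF_q^r$.

We apply Lemma~\ref{lem:elementary} to $\DD_2$, and then Proposition~\ref{prop:width} until the width is less than $448$. This takes $O(\log L)$ steps, each of which multiplies the number of tables by $L^{O(1)}$.

We define \emph{distinguished} tables along the way. In $\DD_1$ the only one is $X$. In a refinement, they are the principal children of the distinguished tables. In Lemma~\ref{lem:elementary}, they are the tables attached to distinguished ones by point (1). At the end we add equally many copies of each distinguished table, joined to it by identity arrows, until the copies form a proportion at least $1-\varepsilon$ of all tables.

The resulting diagram $\DD_3$ has a moderate number $\rho$ of tables, each of size at most $Kq^{448}$. Its solutions form a subgroup of $\ZZ^{n_k}$, where $n_k\leq\rho Kq^{448}$. Each $f\in V$ gives a solution $\lambda_f$, by pushing forward at every step and placing it at $z=0$ in Lemma~\ref{lem:elementary}. This solution is non-negative and has mass $N$ in every table. The sum of its entries is $w_0=\rho N$.

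In $\DD_1$ the solutions given by elements of $V$ have no collision. At each refinement, we fix the random choices so that the total number of collisions, averaged over $f$, is at most its expectation. In Lemma~\ref{lem:elementary}, no table has more collisions than some table of $\DD_2$, since a pushforward can only increase their number. By \eqref{eq:collisions}, the average over $f$ of the total number of collisions of $\lambda_f$ is therefore at most $QN^2/K$, for a moderate $Q$.

We enlarge $Q$ so that it also bounds $\rho$, the ratio $N/k^2$, and the product of $64^t$ with the costs of all refinements. None of these bounds depends on $K$. We now let $K$ be the least power of $q$ with
\begin{equation}\label{eq:K}
K\geq k^2Q^3L^2.
\end{equation}
For large $k$ we do have $K\leq k^3$, and $n_k/k^2$ is moderate.

\begin{proposition}\label{prop:distance}
A non-zero solution of $\DD_3$ whose entries sum to zero has at least $(2-o(1))w_0$ non-zero entries. Moreover, the map $f\mapsto\lambda_f$ is injective.
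\end{proposition}

\begin{proof}
Let $\lambda$ be such a solution. We may assume that it has fewer than $2w_0$ non-zero entries, so that $|\lambda|\leq2Q^2k^2\leq K/Q$. By (R2), Lemma~\ref{lem:elementary}, Proposition~\ref{prop:merge} and Lemma~\ref{lem:rigid}, it comes from a family $(\mu^z)_{z\in Z}$ of measures on $V$. All the intermediate measures have supports of size at most $K$.

The sum of the entries of $\lambda$ is $w_0$ times the total mass of the $\mu^z$. This mass is zero and the $\mu^z$ do not all vanish, so $\sum_z\|\mu^z\|\geq2$. By \eqref{eq:outer}, the supports of the corresponding measures on $X$ have total size at least $2(1-3\varepsilon)N$.

By (R3) and Lemma~\ref{lem:basic}(3), each of the $O(\log L)$ refinements multiplies the average size of the supports on distinguished tables by at least $1-\varepsilon$. Hence $\lambda$ has at least
\[
2(1-\varepsilon)^{O(\log L)}\rho N=(2-o(1))w_0
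\]
non-zero entries. For $f\neq f'$, the same inequalities applied to the measure $[f]-[f']$ show that $\lambda_f-\lambda_{f'}\neq0$.
\end{proof}

\subsection{Removing the collisions}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
Let $E_f=\max(\lambda_f-1,0)$, computed entry by entry. The sum of its entries is at most the number of collisions of $\lambda_f$. By \eqref{eq:K}, the average of this number is at most $k^2/L^2$. So the entries of $E_f$ sum to at most $2k^2/L^2$ for at least half of the $p^{k^2}$ elements of $V$.

The number of non-negative vectors of $\ZZ^{n_k}$ with this property is at most
\[
(n_k+1)^{2k^2/L^2}=\exp(O(k^2/L)).
\]
Hence one vector $E$ equals $E_f$ for at least $\exp(k^2)$ elements $f$. We put
\[
\mathcal X=\{\lambda_f-E: E_f=E\}.
\]
Its elements are vectors of zeros and ones, all with the same sum $w\leq w_0$. By Proposition~\ref{prop:distance}, there are at least $\exp(k^2)$ of them.

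The real span of their differences is defined over the rationals. So the support of any of its non-zero vectors contains that of a non-zero integral combination of differences. Such a combination is a solution of $\DD_3$ whose entries sum to zero, and Proposition~\ref{prop:distance} gives (2).

Finally, let $C_0$ be such that $n_k\leq k^2L^{C_0\log L}$ for all large admissible $k$. Given $n$, take the largest admissible $k$ for which this bound is at most $n$, and pad the vectors with zeros. Consecutive admissible integers have bounded ratio, so $k^2\geq n/(\log n)^{O(\log\log n)}$. This gives (1).
\end{proof}

\subsection{From subspaces to lattices}

\begin{proof}[Proof of Theorem~\ref{thm:kissing}]
Let $\mathcal L_0\subset\ZZ^n$ be the group generated by $\mathcal X$. Let $y\in\mathcal L_0$ be non-zero, and write it as a combination of elements of $\mathcal X$ whose coefficients sum to $\delta$. If $\delta\neq0$, the entries of $y$ sum to $\delta w$. If $\delta=0$, then $y$ has at least $w$ non-zero entries, by Theorem~\ref{thm:density}. In both cases
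\begin{equation}\label{eq:l1}
\sum_i|y_i|\geq w.
\end{equation}

Only finitely many non-zero vectors of $\ZZ^n$ violate \eqref{eq:l1}, and the group $\ZZ^n/\mathcal L_0$ is residually finite. So $\mathcal L_0$ is contained in a subgroup $\mathcal L$ of finite index in $\ZZ^n$ all of whose non-zero vectors satisfy \eqref{eq:l1}.

For such a vector $y$ we have $\sum_iy_i^2\geq\sum_i|y_i|\geq w$. The elements of $\mathcal X$ are therefore shortest vectors of $\mathcal L$ for the Euclidean norm.

More generally, since $y$ is integral, its $j$ largest entries in absolute value sum to at least $\min(j,w)$, for every $j$. Thus $(|y_i|)_i$ weakly majorises each element of $\mathcal X$. By Ky Fan's dominance principle, the elements of $\mathcal X$ are shortest vectors of $\mathcal L$ for every symmetric norm.
\end{proof}

\end{document}
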